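\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={15cm,23cm}]{geometry}

\newcommand{\rmd}{{\mathrm d}}
\newcommand{\rme}{{\mathrm e}}
\newcommand{\rmi}{{\mathrm i}}
\newcommand{\Ord}{{\mathrm O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\ent}{{\mathsf h}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
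\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A many-body mobility edge for parity-check Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the quantum variance of local observables for the Hamiltonian of a
low-density parity-check code in a transverse field. On graphs with few short
cycles the estimate yields eigenstate thermalisation at high temperature, for
every eigenbasis and under all small local perturbations. The proof rests on a
positive commutator inequality for the size of an operator on a tree. For
random regular codes of large fixed degree, in a weak random longitudinal
field, the same Hamiltonians have only localised eigenstates at low energy
density. They therefore have a many-body mobility edge, as expected by Yin,
Nandkishore and Lucas.
\end{abstract}

\section{Introduction}

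The theory of many-body localisation began with the prediction that a single
interacting Hamiltonian can have localised eigenstates at low energy density and
thermal ones at higher energy density \cite{BAA,GMP}. This coexistence is called
a \emph{many-body mobility edge}. Its existence has been disputed, and there are
heuristic arguments against it on Euclidean lattices \cite{DHMS}. Approximate and
numerical methods find it in mean-field spin glasses \cite{LPS,BLPS}, where each
spin interacts with all the others.

For interactions of bounded degree, Yin, Nandkishore and Lucas \cite{YNL} have
proved one half of the picture. They showed that all low-energy eigenstates of a
weakly perturbed error-correcting code are localised; see \cite{YW} for
extensions, and \cite{PSBRK} for the underlying classical spin glass. They state
that they expect a genuine mobility edge, but that they have not proved the
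high-energy eigenstates to be delocalised.

The property expected of those eigenstates is the eigenstate thermalisation
hypothesis \cite{Deu,Sre}, the many-body counterpart of quantum ergodicity. Let
$\psi_\alpha$ be an orthonormal eigenbasis of a Hamiltonian on $n$ spins, let
$p_\alpha$ be the Gibbs weights, and let $\omega$ be the Gibbs state. In its weak
form the hypothesis asserts that
\begin{equation}\label{eq:eth}
 \lim_{n\to\infty}\sum_\alpha p_\alpha
 \bigl|\langle\psi_\alpha,O\psi_\alpha\rangle-\omega(O)\bigr|^2=0
\end{equation}
for local observables $O$. In translation-invariant systems \eqref{eq:eth}
follows from spatial clustering, if either the observable or the basis is adapted
to the translations \cite{BKL,Mori}. That argument makes no use of the dynamics,
and its conclusion can depend on the basis \cite{DER}. No general proof is known
for local Hamiltonians; see the recent account \cite{Huv}. The codes considered
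here have no translation symmetry.

In this article we prove \eqref{eq:eth} at high temperature for an open set of
parity-check Hamiltonians, on any regular graph of sufficiently large degree with
few short cycles. We then show that this set contains Hamiltonians whose
low-energy eigenstates are all localised. To our knowledge this is the first
proof that both phases occur for one qubit Hamiltonian with interactions of
bounded degree. Precise statements are given in the next section.

\section{Notation and statement of results}

\subsection{Parity-check Hamiltonians}

A \emph{Tanner graph of degree $d$} will mean a simple bipartite graph with $n$
\emph{qubits}, each of degree $d$, and $n/2$ \emph{checks}, each of degree $2d$.
We identify a check $c$ with its set of neighbours, and write $B$ for the
check--qubit incidence matrix. For $x\in\mathbb F_2^n$ the Hamming weight is
$|x|$. Thus $|Bx|$, with $Bx$ reduced modulo $2$, is the number of checks that $x$
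violates. There are at least $2^{n/2}$ solutions of $Bx=0$.

Let $X_i,Y_i,Z_i$ be the Pauli matrices of qubit $i$, acting on
$\ell^2(\mathbb F_2^n)$, and let $Z_c=\prod_{i\in c}Z_i$. We study
\begin{equation}\label{eq:H}
 H=H_0+V,\qquad
 H_0=\sum_c\frac{1-Z_c}2-\frac\Gamma2\sum_iX_i .
\end{equation}
The first sum is multiplication by $|Bx|$, and $\Gamma>0$ is the transverse field.

A \emph{string} $\sigma$ is a tensor product of matrices from $\{1,X,Y,Z\}$. Its
support is the set of qubits where the factor is not $1$, and $|\sigma|$ is the
size of the support. We abbreviate $i\in\supp\sigma$ to $\sigma\ni i$. Fix
$r\geq2$. We call $V=\sum_{\sigma\neq1}v_\sigma\sigma$, with real coefficients, a
\emph{perturbation of range $r$ and strength $\eta$} if each string that occurs is
supported within graph distance $r$ of some qubit, and
$\sum_{\sigma\ni i}|v_\sigma|\leq\eta$ for every $i$. We write $\cO_r(o)$ for the
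operators of norm at most $1$ supported within distance $r$ of the qubit $o$. The
number of qubits in such a ball is bounded by some $s=s(d,r)$.

\subsection{Two properties of the graph}

The \emph{injectivity radius} $R(o)\geq1$ is the largest integer $R$ such that the
ball of radius $R$ about the qubit $o$ induces a tree. This is the only feature of
the graph that enters at high temperature.

At low energy we need an energy barrier. We say that the graph has the
\emph{barrier property} if
\begin{equation}\label{eq:barrier}
 |Bx|>\frac n{200}\qquad\text{whenever}\qquad
 \frac n{1000}\leq|x|\leq\frac n{12}.
\end{equation}

\subsection{Eigenstate thermalisation and the mobility edge}

Let $\psi_\alpha$ be \emph{any} orthonormal eigenbasis of $H$, with eigenvalues
$E_\alpha$. For real $\beta$ put $\cZ=\Tr\rme^{-\beta H}$,
$p_\alpha=\rme^{-\beta E_\alpha}/\cZ$ and
$\omega(O)=\Tr(\rme^{-\beta H}O)/\cZ$. The \emph{quantum variance} is
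\begin{equation}
 \Var_\beta(O)=\sum_\alpha p_\alpha
 \bigl|\langle\psi_\alpha,O\psi_\alpha\rangle-\omega(O)\bigr|^2 .
\end{equation}
We write $O(t)=\rme^{\rmi tH}O\rme^{-\rmi tH}$. Our main estimate is the following.

\begin{theorem}\label{thm:main}
Let $0<\Gamma\leq1$, $d\geq100/\Gamma^2$ and $r\geq2$. There are positive constants
$\eta_0,\beta_0,\gamma,C$, depending only on $d,\Gamma,r$, with the following
property. Consider \eqref{eq:H} on any Tanner graph of degree $d$, with $V$ of range
$r$ and strength $\eta_0$, and let $|\beta|\leq\beta_0$. For every qubit $o$ and
every $O\in\cO_r(o)$, the operator $\tilde O=O-\omega(O)$ satisfies
\begin{equation}\label{eq:decay}
 \bigl|\omega\bigl(\tilde O^*\tilde O(t)\bigr)\bigr|
 \leq C\bigl(\rme^{-\gamma|t|}+\rme^{C|t|-R(o)}\bigr),\qquad t\in\mathbb R,
\end{equation}
and, for every $\nu\in\mathbb R$,
\begin{equation}\label{eq:offdiag}
 \sum_{|E_{\alpha'}-E_\alpha-\nu|\leq1/R(o)}
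 p_\alpha\bigl|\langle\psi_{\alpha'},\tilde O\psi_\alpha\rangle\bigr|^2
 \leq\frac C{R(o)} .
\end{equation}
In particular $\Var_\beta(O)\leq C/R(o)$.
\end{theorem}

No randomness is involved in theorem \ref{thm:main}. For the opposite behaviour we
add longitudinal fields $h=(h_i)$, and consider
\begin{equation}\label{eq:Hh}
 H=H_0+V+\sum_ih_iZ_i .
\end{equation}

\begin{theorem}\label{thm:loc}
There is an absolute constant $\Gamma_0>0$ with the following property. Let
$0<\Gamma\leq\Gamma_0$, let $d$ and $r$ be fixed, let $\eta>0$ be small enough in
terms of $d,\Gamma,r$, and let $n$ be large enough in terms of these and $\eta$.
Consider a Tanner graph of degree $d$ with the barrier property, and a perturbation
$V$ of range $r$ and strength $\eta$. For all $h\in[-\eta,\eta]^n$ outside a set of
relative volume at most $\rme^{-n/2}$, the Hamiltonian \eqref{eq:Hh} satisfies:
\begin{itemize}
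\item[(a)] every normalised eigenvector with eigenvalue at most $n/800$ has mass at
least $1-\rme^{-n}$ in a single Hamming ball of radius $n/500$, and there are at
least $2^{n/2}$ such eigenvalues, counted with multiplicity;
\item[(b)] $\frac1n\sum_i\Var_\beta(Z_i)\geq\frac18$ whenever
$800\leq\beta\leq1/(10\Gamma)$.
\end{itemize}
\end{theorem}

Part (a) is a variant of the theorem of \cite{YNL}. We prove it in full because we
need $\Gamma_0$ to be independent of $d$. That independence allows the hypotheses of
the two theorems to hold together.

\begin{theorem}[Mobility edge]\label{thm:edge}
Fix $0<\Gamma\leq\Gamma_0$, $d\geq100/\Gamma^2$ and $r\geq2$. There are positive
constants $\eta,\beta_0,\epsilon,C$ such that, with probability tending to $1$ as
$n\to\infty$, a uniformly random Tanner graph of degree $d$ has the following
property. For every $V$ of range $r$ and strength $\eta$, and all
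$h\in[-\eta,\eta]^n$ outside a set of relative volume at most $\rme^{-n/2}$, the
Hamiltonian \eqref{eq:Hh} satisfies {\rm(a)} and {\rm(b)} of theorem \ref{thm:loc},
and also
\begin{equation}\label{eq:average}
 \frac1n\sum_o\ \sup_{O\in\cO_r(o)}\Var_\beta(O)\leq\frac C{\log n}
 \qquad\text{for all }|\beta|\leq\beta_0 .
\end{equation}
As $\beta$ varies over $[-\beta_0,\beta_0]$, the energy density $\omega(H)/n$ takes
every value in $[\frac14-\epsilon,\frac14+\epsilon]$.
\end{theorem}

The two phases can be distinguished by the order parameter
$q(\psi)=\frac1n\sum_i\langle\psi,Z_i\psi\rangle^2$. Two independent measurements of
$\psi$ in the basis $\mathbb F_2^n$ differ on average in $\frac n2(1-q(\psi))$ places.
The proofs give $q(\psi)\geq0.99$ for every eigenvector in (a), whereas
$\sum_\alpha p_\alpha q(\psi_\alpha)=\Ord(\beta^2+1/\log n)$ for $|\beta|\leq\beta_0$.

We should be clear about what is not proved. We say nothing about the energies
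between the two regimes, and so we do not show that a single sharp threshold
separates them. Thermalisation is obtained for most eigenstates rather than for all.
Theorem \ref{thm:main} applies from $d=100$ onwards, but our value of $\Gamma_0$ is
extremely small, so the degree in theorem \ref{thm:edge} is a very large constant.
Finally, our graphs are not Euclidean lattices, and the results do not bear on
\cite{DHMS}.

The proof of theorem \ref{thm:main} has an algebraic part and a dynamical part. In
section \ref{sec:comm} we show that the size of an operator on a tree is a strictly
convex function of time. Operator size is a standard measure of scrambling
\cite{RSS}, and upper bounds on operator growth on sparse graphs are known
\cite{BGL}. We need a lower bound, in the form of a positive commutator estimate
\cite{Mou}. In section \ref{sec:dyn} we convert it into decay of correlations by a
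complex deformation \cite{AC}, a method applied in \cite{JP,BFS} to small systems
coupled to free reservoirs. Section \ref{sec:proof} completes the proof. Theorem
\ref{thm:loc} is proved in section \ref{sec:loc}, and theorem \ref{thm:edge} in
section \ref{sec:examples}.

Throughout sections \ref{sec:comm}--\ref{sec:proof} and the appendix, the hypotheses
of theorem \ref{thm:main} on $d$ and $\Gamma$ are in force, $V$ has range $r$ and
strength $\eta\leq1$, and constants depend only on $d,\Gamma,r$.

\section{Commutator argument}\label{sec:comm}

\subsection{The space of observables}

Let $\tau$ be the normalised trace, and let $\cK$ be the space of all operators on
$\ell^2(\mathbb F_2^n)$, with inner product $\langle\xi,\xi'\rangle=\tau(\xi^*\xi')$.
It is a tensor product of $n$ four-dimensional spaces, and the strings form an
orthonormal basis. We write $\Omega$ for the identity, regarded as a vector of $\cK$.
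Let $\pi_j$ be the projection onto the span of the strings $\sigma\ni j$, and put
\[
 N_S=\sum_{j\in S}\pi_j,\qquad N=\sum_j\pi_j .
\]
Then $N\sigma=|\sigma|\sigma$, so $N\geq1$ on $\Omega^\perp$. The Liouvillians
$L=[H,\,\cdot\,]$ and $L_0=[H_0,\,\cdot\,]$ are self-adjoint on $\cK$, and
$O(t)=\rme^{\rmi tL}O$.

We label a string by the set $a$ of qubits carrying $X$ or $Y$ and the set $b$ of
qubits carrying $Z$ or $Y$. A check $c$ is \emph{odd} if $|a\cap c|$ is odd, and we
put $t_c=|b\cap c|$. With $\ell_P=\frac12[P,\,\cdot\,]$ we have
\[
 L_0=-\Gamma\sum_i\ell_{X_i}-\sum_c\ell_{Z_c}.
\]
The operator $\ell_P$ annihilates $\sigma$ if $P$ commutes with $\sigma$, and otherwise
sends it to $P\sigma$. Hence $L_0$ acts by two kinds of \emph{move}, where $+$ denotes
symmetric difference:
\begin{itemize}
\item move $i$ is allowed when $i\in b$, replaces $a$ by $a+\{i\}$, and has an amplitude
of modulus $\Gamma$;
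\item move $c$ is allowed when $c$ is odd, replaces $b$ by $b+c$, and has an amplitude of
modulus $1$.
\end{itemize}
Define the \emph{size} operator $\cS$ by $\cS\sigma=(2d|a|+|b|)\sigma$. It is a sum of
one-qubit terms. The two moves change the size by
\begin{equation}\label{eq:increments}
 \Delta_i=\begin{cases}2d,&i\notin a,\\-2d,&i\in a,\end{cases}
 \qquad\qquad\Delta_c=2d-2t_c .
\end{equation}
The first two time derivatives of $\cS$ under $L_0$ are the self-adjoint operators
\begin{equation}\label{eq:AM}
 A=\rmi[L_0,\cS],\qquad M=\rmi[L_0,A]=-[L_0,[L_0,\cS]] .
\end{equation}
Both annihilate $\Omega$.

\subsection{Operator growth on the tree}

These definitions make sense on the infinite tree with qubits of degree $d$ and checks of
degree $2d$, if we restrict to finite linear combinations of finitely supported strings.

\begin{proposition}\label{prop:tree}
On the infinite tree, $\langle\xi,M\xi\rangle\geq\langle\xi,N\xi\rangle$ for every finite
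linear combination $\xi=\sum_\sigma\xi_\sigma\sigma$.
\end{proposition}

\begin{proof}
Root the tree at a qubit. Each check then has one parent and $2d-1$ children, and each
qubit has at most one parent and at least $d-1$ children. Splitting the real matrix $B$
into its parent and child parts gives $\|B\|\leq\sqrt d+\sqrt{2d}$, so
\begin{equation}\label{eq:Bnorm}
 \|B\|^2\leq6d .
\end{equation}
Let $m=m(\sigma)$ be the number of odd checks. The qubits of $a$ have at least $(d-1)|a|$
distinct children. Each of these is odd unless it has a child in $a$, and at most $|a|$
checks have a child in $a$. Therefore
\begin{equation}\label{eq:odd}
 m\geq(d-2)|a| .
\end{equation}

By \eqref{eq:AM}, the matrix element of $M$ from $\sigma$ to $\sigma'$ is a sum over
sequences of two allowed moves from $\sigma$ to $\sigma'$. A sequence whose moves change
the size by $\Delta_1$ and then $\Delta_2$ contributes the product of its amplitudes times
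$\Delta_1-\Delta_2$.

\emph{A move followed by its reversal.} Here $\Delta_2=-\Delta_1$, so the diagonal element
is
\begin{align}
 M_{\sigma\sigma}&=4\Gamma^2d\,(|b|-2|a\cap b|)+4\sum_{c\text{ odd}}(d-t_c)\nonumber\\
 &\geq(4\Gamma^2d-4)|b|+(4d-4)m-8d|a| .\label{eq:diag}
\end{align}
We have used $\Gamma\leq1$, and the bound $\sum_{c\text{ odd}}t_c\leq m+|b|$, which holds
because distinct checks have disjoint sets of children.

\emph{Two moves with disjoint supports.} The corresponding operators commute, so the two
orders have the same product of amplitudes. By \eqref{eq:increments} the increments do not
depend on the order. The two contributions therefore cancel.

\emph{A qubit $i$ and a check $c\ni i$.} Of the two strings that are linked, let $\sigma$ be
the one with $i\notin a$ and $\sigma'$ the other. Starting from $\sigma$, the order $i,c$
requires $i\in b$ and the order $c,i$ requires $i\notin b$. So at most one order is allowed,
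and by \eqref{eq:increments} it contributes a term of modulus $2\Gamma t_c(\sigma)$. The pair
$\{\sigma,\sigma'\}$ thus lowers $\langle\xi,M\xi\rangle$ by at most
\[
 4t_c(\sigma)|\xi_\sigma||\xi_{\sigma'}|
 \leq\frac{4t_c(\sigma)^2}w|\xi_\sigma|^2+w|\xi_{\sigma'}|^2 .
\]
We choose $w=d/2$ if $i$ is the parent of $c$, and $w=d^2/2$ if $i$ is a child of $c$. Now
sum over all such pairs. A given string, in the role of $\sigma'$, receives at most
$d\cdot d/2+d^2/2=d^2$ for each $i\in a$. In the role of $\sigma$ it receives at most
\[
 \sum_c4t_c^2\Bigl(\frac2d+2d\cdot\frac2{d^2}\Bigr)=\frac{24}d\sum_ct_c^2\leq144|b|,
\]
by \eqref{eq:Bnorm}. The total coefficient of its squared amplitude is at most
\begin{equation}\label{eq:mixed}
 d^2|a|+144|b| .
\end{equation}

\emph{Two checks $c\neq c'$ with a common qubit $i$.} The common qubit is unique, and both
checks must be odd. Since $Z_c$ and $Z_{c'}$ commute, the two orders have the same product
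of amplitudes. Making one move first changes the increment of the other by $-2$ if
$i\notin b$, and by $+2$ if $i\in b$. The two orders therefore sum to a term of modulus $4$.

Call a check \emph{heavy} in a string if at least $d-1$ of its children lie in $b$. There
are at most $|b|/(d-1)$ heavy checks. Put $w_c=4$ if $c$ is odd and heavy, $w_c=1/4$ if $c$
is odd and not heavy, and $w_c=0$ otherwise. Let $\sigma$ and $\sigma'$ be linked by the
moves $c,c'$. At least $2d-2$ children of $c$ belong to $b$ in exactly one of these strings,
so $c$ is heavy in at least one of them. Hence $w_c(\sigma)w_c(\sigma')\geq1$, and likewise
for $c'$. The pair lowers $\langle\xi,M\xi\rangle$ by at most
\[
 8|\xi_\sigma||\xi_{\sigma'}|\leq
 4w_c(\sigma)w_{c'}(\sigma)|\xi_\sigma|^2+4w_c(\sigma')w_{c'}(\sigma')|\xi_{\sigma'}|^2 .
\]
Summing over unordered pairs of checks and using \eqref{eq:Bnorm}, a given string receives
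at most
\begin{equation}\label{eq:checks}
 2\sum_i\Bigl(\sum_{c\ni i}w_c\Bigr)^2\leq12d\sum_cw_c^2
 \leq12d\Bigl(\frac{16|b|}{d-1}+\frac m{16}\Bigr)\leq194|b|+\frac{3d}4m,
\end{equation}
since $d\geq100$.

These cases are exhaustive. Subtract \eqref{eq:mixed} and \eqref{eq:checks} from
\eqref{eq:diag}, and use $\Gamma^2d\geq100$ and \eqref{eq:odd}. The coefficient of
$|\xi_\sigma|^2$ that remains is at least
\[
 58|b|+3dm-(d^2+8d)|a|\geq58|b|+(2d^2-14d)|a|\geq|a|+|b|\geq|\sigma| .\qedhere
\]
\end{proof}

\subsection{Graphs with cycles}

Proposition \ref{prop:tree} cannot hold on a finite graph, where $H_0-\tau(H_0)$ is a
conserved vector orthogonal to $\Omega$. It does hold up to an error supported far from a
given qubit. Fix a qubit $o$, write $R=R(o)$, and let
\[
 F=\{j:\dist(j,o)\geq R-4\}.
\]

\begin{lemma}\label{lem:finite}
There is a constant $C_0$ such that $M+C_0N_F\geq N$ on $\cK$.
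\end{lemma}

\begin{proof}
The operator $M$ is a sum of multiples of $[\ell_P,[\ell_{P'},\cS]]$, where $P$ and $P'$
range over the $X_i$ and $Z_c$. Such a term vanishes unless the supports of $P$ and $P'$
meet. It acts on their union $S$, which has diameter at most $4$. The term and its adjoint
annihilate $\Omega$, so its quadratic form is bounded in modulus by that of $CN_S$.

Let $\Lambda$ be the set of qubits at distance less than $R$ from $o$. Let $M_\Lambda$ be
the sum of the terms with $S\subseteq\Lambda$. This operator is the same for our graph as
for the infinite tree, since their balls of radius $R$ are isomorphic. Every other term has
$S\subseteq F$. Applying proposition \ref{prop:tree} to combinations of strings supported
in $\Lambda$, we obtain $M_\Lambda+CN_{F\cap\Lambda}\geq N_\Lambda$. All these operators act
only on the factors in $\Lambda$, so the inequality holds on $\cK$. It remains to add
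$M-M_\Lambda\geq-CN_F$ and $N_F\geq N-N_\Lambda$.
\end{proof}

\section{Dynamical argument}\label{sec:dyn}

We shall add a damping term on $F$ to the evolution, and conjugate the resulting generator
into one that is strictly dissipative on $\Omega^\perp$. The first two subsections provide
the tools.

\subsection{Local sums}

A \emph{local sum} is a countable family of operators $\Phi_k$ on $\cK$, each acting only on
the factors in a designated non-empty set $S_k$ of qubits. We use the same letter for the
family and its sum, and define, for $\mu\geq0$,
\[
 \|\Phi\|_\mu=\max_i\sum_{k:\,i\in S_k}\rme^{\mu|S_k|}\|\Phi_k\|,\qquad
 \tn\Phi_\mu=\sum_k\rme^{\mu|S_k|}\|\Phi_k\| .
\]
The second quantity dominates the operator norm. The commutator $\ad_\Phi\Psi=[\Phi,\Psi]$
is the family of commutators of terms whose sets intersect, each being assigned the union
of the two sets. The following two lemmas are of a familiar kind; compare \cite{ADHH} and
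\cite{BHM} respectively.

\begin{lemma}\label{lem:conj}
If $\mu\geq1$ and $\|\Phi\|_\mu\leq1/8$, then for $p=0,1,2$,
\[
 \Bigl\|\rme^\Phi\Psi\rme^{-\Phi}-\sum_{0\leq l<p}\frac{\ad_\Phi^l\Psi}{l!}\Bigr\|_{\mu-1}
 \leq2\bigl(4\|\Phi\|_\mu\bigr)^p\|\Psi\|_\mu .
\]
The same holds with $\tn\cdot$ in place of $\|\cdot\|$ on the left and for $\Psi$.
\end{lemma}

\begin{proof}
Let $0<\delta\leq\mu$. A qubit in $S\cup S'$ lies in $S$ or in $S'$. In the first case the
sum over $S'$ meeting $S$ costs a factor $|S|$, and in the second case the roles are
exchanged. Since $|S|\rme^{-\delta|S|}\leq1/(\rme\delta)$, we get
\[
 \|[\Phi,\Psi]\|_{\mu-\delta}\leq\frac4{\rme\delta}\|\Phi\|_\mu\|\Psi\|_\mu,\qquad
 \tn{[\Phi,\Psi]}_{\mu-\delta}\leq\frac2{\rme\delta}\|\Phi\|_\mu\tn\Psi_\mu .
\]
Apply this $l$ times with $\delta=1/l$, and use $(l/\rme)^l\leq l!$. The $l$th term of the
exponential series is then bounded by $(4\|\Phi\|_\mu)^l$ times the norm of $\Psi$.
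\end{proof}

\begin{lemma}\label{lem:relative}
If a local sum satisfies $\Phi\Omega=\Phi^*\Omega=0$, then
$|\langle\xi,\Phi\xi\rangle|\leq2\|\Phi\|_1\langle\xi,N\xi\rangle$.
\end{lemma}

\begin{proof}
For $\emptyset\neq S\subseteq S_k$, let $v_{k,S}$ and $v'_{k,S}$ be the components of
$\Phi_k\Omega$ and $\Phi_k^*\Omega$ along the strings with support exactly $S$. Put
\[
 \Phi_k'=\Phi_k-\langle\Omega,\Phi_k\Omega\rangle
 -\sum_{\emptyset\neq S\subseteq S_k}
 \bigl(|v_{k,S}\rangle\langle\Omega|_S+|\Omega\rangle\langle v'_{k,S}|_S\bigr),
\]
where the rank-one operators act on the factors in $S$. By hypothesis
$\sum_kv_{k,S}=\sum_kv'_{k,S}=0$ for each $S$, and
$\sum_k\langle\Omega,\Phi_k\Omega\rangle=0$. Hence $\Phi=\sum_k\Phi'_k$. Each $\Phi'_k$ and
its adjoint annihilate $\Omega$, and $\|\Phi'_k\|\leq2^{|S_k|+1}\|\Phi_k\|$. It follows that
$|\langle\xi,\Phi_k'\xi\rangle|\leq2\rme^{|S_k|}\|\Phi_k\|\langle\xi,N_{S_k}\xi\rangle$, and
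we sum over $k$.
\end{proof}

\subsection{The Gibbs state as a deformation of the trace}

Lemma \ref{lem:finite} is adapted to the trace $\tau=\langle\Omega,\,\cdot\,\rangle$. To
reach non-zero $\beta$ we write $\omega$ in exponential form, in the manner of Kirkwood and
Thomas \cite{KT}.

\begin{proposition}\label{prop:gibbs}
There is a constant $C_1$ such that, for $|\beta|\leq1/(2C_1)$, there is a local sum $U$ with
\[
 U\Omega=0,\qquad\|U\|_3\leq C_1|\beta|,\qquad
 \omega(\xi)=\langle\Omega,\rme^U\xi\rangle\quad\text{for all }\xi\in\cK .
\]
\end{proposition}

\begin{proof}
We treat $\beta\geq0$; for negative $\beta$ replace $H$ by $-H$. Write $\sigma_S$ for the
string that agrees with $\sigma$ on $S$ and is $1$ elsewhere. Linear functionals on $\cK$
form a commutative algebra, with unit $\tau$, under the product
\[
 (f*g)(\sigma)=\sum_{S\subseteq\supp\sigma}f(\sigma_{S^c})\,g(\sigma_S).
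\]
Exponentials and logarithms of functionals will refer to this product. A functional that
vanishes at $\Omega$ is nilpotent. Hence $u=\log\omega$ is well defined and smooth in
$\beta$, with $u(\Omega)=0$, and $u=0$ at $\beta=0$. Let
\[
 U=\sum_{\sigma\neq1}u(\sigma)\,|\Omega\rangle\langle\sigma|_{\supp\sigma}.
\]
Then $U\Omega=0$ and $f\circ U=f*u$ for every $f$, so $\tau\circ\rme^U=\rme^u=\omega$.

For $\mu\geq0$ put $|f|_\mu=\sum_\sigma|f(\sigma)|\rme^{\mu|\sigma|}$, and let $|f|_{\mu,i}$
be the same sum restricted to $\sigma\ni i$. Then $\|U\|_\mu=\max_i|u|_{\mu,i}$, and
\begin{equation}\label{eq:leibniz}
 |f*g|_\mu\leq|f|_\mu|g|_\mu,\qquad
 |f*g|_{\mu,i}\leq|f|_{\mu,i}|g|_\mu+|f|_\mu|g|_{\mu,i}.
\end{equation}
Expand $H=\tau(H)+\sum_{P\neq1}J_PP$ in strings. We have $|P|\leq s$ and
$\sum_{P\ni i}|J_P|\leq d$. With the notation $f^P(\xi)=f(P\xi)$, differentiation of the
Gibbs state in $\beta$ gives
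\[
 u'=\omega'*\rme^{-u}=-\sum_PJ_P\,\omega^P*\rme^{-u}+\text{a multiple of }\tau .
\]
Let $u_P$ be the restriction of $u$ to the strings whose support meets that of $P$.
Multiplication by $\rme^{u-u_P}$ involves only qubits outside $\supp P$, so it commutes with
$f\mapsto f^P$. Consequently
\[
 \omega^P*\rme^{-u}=(\rme^{u_P})^P*\rme^{-u_P}.
\]
Suppose that $\mu\leq4$ and $\max_j|u|_{\mu,j}\leq1$. Then $|u_P|_\mu\leq s$, and
\eqref{eq:leibniz} gives $|\rme^{\pm u_P}|_\mu\leq\rme^s$ and
$|\rme^{\pm u_P}|_{\mu,i}\leq\rme^s|u_P|_{\mu,i}$. Moreover $|f^P|_\mu\leq\rme^{\mu s}|f|_\mu$,
and $|f^P|_{\mu,i}\leq\rme^{\mu s}|f|_{\mu,i}$ if $i\notin\supp P$. Therefore
\[
 |\omega^P*\rme^{-u}|_{\mu,i}\leq\rme^{6s}\bigl(\mathbf 1_{P\ni i}+2|u_P|_{\mu,i}\bigr).
\]
The sum of $|J_P|$ over those $P$ that meet a given $\sigma$ is at most $d|\sigma|$. With
$C_1=d\,\rme^{6s}$ we arrive at
\begin{equation}\label{eq:uprime}
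 |u'|_{\mu,i}\leq C_1+2C_1\sum_{\sigma\ni i}|\sigma|\,|u(\sigma)|\,\rme^{\mu|\sigma|}.
\end{equation}

Now let $\mu(\beta)=4-2C_1\beta$ and $y_i(\beta)=|u|_{\mu(\beta),i}$. These are Lipschitz
functions vanishing at $\beta=0$. Differentiating the weight cancels the last term of
\eqref{eq:uprime}. So $y_i'\leq C_1$ almost everywhere, for as long as $\max_jy_j\leq1$ and
$\mu\geq0$. By continuity, $y_i\leq C_1\beta$ on $[0,1/(2C_1)]$, and on that interval
$\mu(\beta)\geq3$.
\end{proof}

\subsection{The damped evolution}

Let $\langle\xi,\xi'\rangle_\omega=\omega(\xi^*\xi')$, and let $H_{\rm R}$ denote right
multiplication by $H-\tau(H)$. This is a self-adjoint local sum with $\|H_{\rm R}\|_4\leq C$,
and $\langle\xi,\xi'\rangle_\omega$ is a positive multiple of
$\langle\xi,\rme^{-\beta H_{\rm R}}\xi'\rangle$. Since $L$ commutes with $H_{\rm R}$, it is
self-adjoint for the new inner product too. The adjoint of $\pi_j$ for this inner product is
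\[
 \pi_j^\dagger=\rme^{\beta H_{\rm R}}\pi_j\rme^{-\beta H_{\rm R}}.
\]
For a small constant $\theta>0$, to be fixed below, define
\begin{equation}\label{eq:generator}
 \cD=\sum_{j\in F}\pi_j^\dagger\pi_j,\qquad\cG=\rmi L-C_0\theta\,\cD .
\end{equation}
The operator $\cD$ is non-negative for $\langle\cdot,\cdot\rangle_\omega$. Hence
$\rme^{t\cG}$, $t\geq0$, is a contraction in the associated norm $\|\cdot\|_\omega$. From
$L\Omega=\pi_j\Omega=0$ we also get
\begin{equation}\label{eq:vacua}
 \cG\Omega=0,\qquad\omega\circ\cG=0 .
\end{equation}

\begin{proposition}\label{prop:damped}
There are constants $\theta,\eta_0,\beta_0>0$ such that the following holds for
$\eta\leq\eta_0$ and $|\beta|\leq\beta_0$. If $O$ is supported on at most $s$ qubits and
$\omega(O)=0$, then
\[
 \bigl|\omega\bigl(O^*\,\rme^{t\cG}O\bigr)\bigr|\leq C\|O\|^2\rme^{-\theta t/2},
 \qquad t\geq0 .
\]
\end{proposition}

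\begin{proof}
The local sums $L_0$, $A$ and $N_F$ have $\|\cdot\|_4$ bounded by a constant, and
$\|L-L_0\|_4\leq C\eta$. We take $\theta$ and $\beta_0$ small enough that $C_0\theta\leq1$
and that lemma \ref{lem:conj} applies to $\beta H_{\rm R}$, $U$ and $\theta A$.

Expand $\rme^{\beta H_{\rm R}}N_F\rme^{-\beta H_{\rm R}}-N_F$ as in that lemma. Each term
arising from $\pi_j$ has $j$ in its designated set. Multiplying it on the right by $\pi_j$
therefore increases neither its set nor its norm. This shows that
$\|\cD-N_F\|_3\leq C|\beta|$. A second use of the lemma, with proposition \ref{prop:gibbs},
gives
\[
 \bigl\|\rme^U\cG\rme^{-U}-(\rmi L_0-C_0\theta N_F)\bigr\|_2\leq C(\eta+|\beta|).
\]
Put $W=\rme^{\theta A}\rme^U$. Since $[A,\rmi L_0]=-M$, a third use of the lemma gives
\begin{equation}\label{eq:deformed}
 W\cG W^{-1}=\rmi L_0-\theta(M+C_0N_F)+\Xi,\qquad
 \|\Xi\|_1\leq C_2(\theta^2+\eta+|\beta|),
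\end{equation}
with $C_2$ independent of $\theta$, $\eta$ and $\beta$.

We have $W\Omega=\Omega$ and $\langle\Omega,W\xi\rangle=\omega(\xi)$. By \eqref{eq:vacua},
both $W\cG W^{-1}$ and its adjoint annihilate $\Omega$. The same is true of $L_0$, $M$ and
$N_F$, and hence of $\Xi$. Choose first $\theta$, and then $\eta_0$ and $\beta_0$, so small
that $\|\Xi\|_1\leq\theta/4$. Lemmas \ref{lem:finite} and \ref{lem:relative} now yield
\[
 \Re\langle\xi,W\cG W^{-1}\xi\rangle\leq-\frac\theta2\langle\xi,N\xi\rangle .
\]
The subspace $\Omega^\perp$ is invariant, and $N\geq1$ there. So the restriction of
$W\rme^{t\cG}W^{-1}$ to $\Omega^\perp$ has norm at most $\rme^{-\theta t/2}$.

Let $O_{\rm L}$ and $O^*_{\rm L}$ denote left multiplication by $O$ and by $O^*$. Then
\[
 \omega\bigl(O^*\,\rme^{t\cG}O\bigr)=\bigl\langle\Omega,\,(WO_{\rm L}^*W^{-1})\,
 (W\rme^{t\cG}W^{-1})\,(WO_{\rm L}W^{-1})\,\Omega\bigr\rangle .
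\]
The first and third factors have norm at most $4\rme^{3s}\|O\|$, by the $\tn\cdot$ form of
lemma \ref{lem:conj} applied twice. The vector $WO_{\rm L}W^{-1}\Omega=WO$ lies in
$\Omega^\perp$, because $\omega(O)=0$. The result follows.
\end{proof}

\section{Eigenstate thermalisation at high temperature}\label{sec:proof}

It remains to remove the damping and to pass from correlations to matrix elements. For the
second step we use the Fej\'er kernel, as Schubert \cite{Sch} does for quantised maps.
Cutting off the time average at the scale set by the short cycles is as in Brammall and Winn
\cite{BW}. A bound of the same order holds for the one-particle problem on regular graphs
\cite{ALM}.

\begin{proof}[Proof of theorem \ref{thm:main}]
Write $g(t)=\omega(\tilde O^*\tilde O(t))$. Since $g(-t)=\overline{g(t)}$, we may assume
$t\geq0$. Duhamel's formula reads
\[
 \tilde O(t)-\rme^{t\cG}\tilde O
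 =C_0\theta\int_0^t\rme^{(t-t')\cG}\,\cD\,\tilde O(t')\,\rmd t' .
\]
The norm of $\pi_j^\dagger$ with respect to $\|\cdot\|_\omega$ equals
$\|\rme^{\beta H_{\rm R}/2}\pi_j\rme^{-\beta H_{\rm R}/2}\|$, which is bounded by lemma
\ref{lem:conj}. Also $\pi_j\xi=\frac14\sum_P[\xi,P]P$, where $P$ runs over $X_j,Y_j,Z_j$,
and $\|\xi\|_\omega$ is at most the operator norm of $\xi$. Using the propagation estimate of
lemma \ref{lem:LR}, we find
\[
 \|\cD\,\tilde O(t')\|_\omega\leq C\sum_{j\in F}\ \max_{P\in\{X_j,Y_j,Z_j\}}\|[O(t'),P]\|
 \leq C\rme^{Ct'-R}.
\]
As $\rme^{t\cG}$ is a contraction, it follows that
$|g(t)-\omega(\tilde O^*\rme^{t\cG}\tilde O)|\leq C\rme^{Ct-R}$. Together with proposition
\ref{prop:damped}, this proves \eqref{eq:decay} with $\gamma=\theta/2$.

Next, expand in the eigenbasis:
\[
 g(t)=\sum_{\alpha,\alpha'}p_\alpha|\langle\psi_{\alpha'},\tilde O\psi_\alpha\rangle|^2
 \rme^{\rmi t(E_{\alpha'}-E_\alpha)}.
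\]
The function
\[
 \frac1T\int_{-T}^T\Bigl(1-\frac{|t|}T\Bigr)\rme^{\rmi tx}\,\rmd t
 =\Bigl(\frac{\sin(Tx/2)}{Tx/2}\Bigr)^2
\]
is non-negative, and exceeds $1/2$ for $|x|\leq1/T$. Take $x=E_{\alpha'}-E_\alpha-\nu$. For any
$0<T\leq R$, the left-hand side of \eqref{eq:offdiag} is then at most
$\frac2T\int_{-T}^T|g(t)|\,\rmd t$. We choose $T=R/(2C)$, where $C\geq1$ is the constant in
\eqref{eq:decay}. The integral is then bounded by a constant, and \eqref{eq:offdiag} follows.
For the quantum variance, take $\nu=0$ and keep the terms $\alpha'=\alpha$.
\end{proof}

The next lemma shows that the theorem covers an interval of energy densities.

\begin{lemma}\label{lem:energy}
For all real $\beta$,
\[
 \beta\Bigl(\frac14-\frac{\omega(H)}n\Bigr)\geq\log\cosh\frac{\beta\Gamma}2-\eta|\beta| .
\]
\end{lemma}

\begin{proof}
In the joint eigenbasis of the $X_i$, the diagonal elements of each $Z_c$ vanish, and those of
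$V$ are at most $\eta n$ in modulus. Jensen's inequality gives
\[
 \cZ(\beta)\geq\rme^{-\beta n/4-\eta|\beta|n}\bigl(2\cosh(\beta\Gamma/2)\bigr)^n .
\]
By convexity of $\log\cZ$, we have $-\beta\omega(H)\geq\log\cZ(\beta)-\log\cZ(0)$, and
$\cZ(0)=2^n$.
\end{proof}

\begin{remark}\label{rem:cumulants}
Proposition \ref{prop:gibbs} gives $\omega(Z_i)=u(Z_i)=\Ord(\beta)$. Also, \eqref{eq:uprime}
with $\mu=2$ shows that each $u'(\sigma)$ is bounded. Hence so is the derivative of
$\omega(P)$ for $|P|\leq s$, and $\omega(H^2)-\omega(H)^2=-\partial_\beta\omega(H)=\Ord(n)$.
The weights $p_\alpha$ are thus concentrated on energies within $\Ord(\sqrt n)$ of
$\omega(H)$.
\end{remark}

\section{Localisation at low energy}\label{sec:loc}

We follow the strategy of \cite{YNL}. Low-energy eigenvectors are first confined to a union
of wells, and the fields $h$ are then used to exclude resonances between wells. For the first
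step we use an exponential weight, as in \cite{CT}.

Put $\delta=1/1000$ and $\lambda=4/\delta$, and take $\Gamma_0=\rme^{-\lambda}/1600$. We
require $\eta\leq\Gamma/4$ and $2\eta\rme^{\lambda s}\leq1/3200$. Write \eqref{eq:Hh} as
$H=|Bx|+K$, so that $\|K\|\leq\Gamma n$. We denote the binary entropy, in natural logarithms,
by $\ent$, and recall that a Hamming ball of radius $\rho n$ with $\rho\leq1/2$ has at most
$\rme^{\ent(\rho)n}$ elements. Throughout, $n$ is large.

\subsection{Wells}

Let $\cL=\{x:|Bx|\leq n/400\}$. If $x,y\in\cL$ then $|B(x+y)|\leq n/200$. By
\eqref{eq:barrier}, their distance is either less than $\delta n$ or greater than $n/12$. The
first alternative is therefore an equivalence relation on $\cL$.

A \emph{well} $\cW$ is the set of configurations within distance $\delta n$ of one equivalence
class. Choose a centre $x_\cW$ in that class. Then $\cW$ lies in the ball of radius $2\delta n$
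about $x_\cW$, and distinct centres are more than $n/12$ apart. In particular, distinct wells
are more than $s$ apart. Let $\Pi_\cW$ be the projection onto $\ell^2(\cW)$, let $H_\cW$ be the
compression of $H$ to that space, and let $\Pi_{\rm out}=1-\sum_\cW\Pi_\cW$.

\begin{lemma}\label{lem:agmon}
If $H\psi=E\psi$ with $\|\psi\|=1$ and $E\leq n/800$, then
$\|\Pi_{\rm out}\psi\|\leq2\rme^{-4n}$.
\end{lemma}

\begin{proof}
Let $\varphi(x)$ be the Hamming distance from $x$ to $\cL$. A string $\sigma$ changes $\varphi$
by at most $|\sigma|$, so
\[
 \|\rme^{\lambda\varphi}K\rme^{-\lambda\varphi}\|
 \leq\Bigl(\frac\Gamma2\rme^\lambda+2\eta\rme^{\lambda s}\Bigr)n\leq\frac n{1600}.
\]
The vector $\chi=\rme^{\lambda\varphi}\psi$ satisfies
$(|Bx|-E+\rme^{\lambda\varphi}K\rme^{-\lambda\varphi})\chi=0$. Taking the inner product with
$\chi$ gives
\[
 \sum_x|Bx|\,|\chi(x)|^2\leq\frac{3n}{1600}\|\chi\|^2 .
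\]
Outside $\cL$ we have $|Bx|>4n/1600$, so at least a quarter of $\|\chi\|^2$ is carried by $\cL$.
On $\cL$ we have $\chi=\psi$. Hence $\|\chi\|\leq2$. Outside the wells $\lambda\varphi>4n$, and
the claim follows.
\end{proof}

\begin{lemma}\label{lem:resonance}
For all $h\in[-\eta,\eta]^n$ outside a set of relative volume at most $\rme^{-n/2}$, the spectra
of $H_\cW$ and $H_{\cW'}$ are at distance at least $2\rme^{-2n}$ whenever $\cW\neq\cW'$.
\end{lemma}

\begin{proof}
Fix $\cW\neq\cW'$. Label the eigenvalues of each compression in increasing order, fix one label
for each, and let $\Delta(h)$ be the difference of the two eigenvalues. Let $D>n/12$ be the
distance between the centres. Define $v_i=(-1)^{(x_\cW)_i}$ where the centres differ, and
$v_i=0$ elsewhere.

The diagonal operator $\sum_iv_iZ_i$ is at least $D-4\delta n$ on $\cW$, and at most
$-D+4\delta n$ on $\cW'$. By the min-max principle,
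\[
 \Delta(h+tv)-\Delta(h)\geq t(2D-8\delta n)\geq tn/8,\qquad t\geq0 .
\]
So on each line in the direction $v$, the set $\{|\Delta|<2\rme^{-2n}\}$ has parameter length at
most $32\rme^{-2n}/n$. Each line that meets the cube enters it through one of at most $n$ faces.
Parametrising by the entry point and $t$ has Jacobian $1$. The set therefore has relative volume
at most $16\rme^{-2n}/\eta$. The wells are disjoint, so there are at most $4^n$ pairs of
eigenvalues to consider, and $4^n\cdot16\rme^{-2n}/\eta\leq\rme^{-n/2}$ for large $n$.
\end{proof}

\subsection{Eigenvectors and their variance}

\begin{proof}[Proof of theorem \ref{thm:loc}]
Take $h$ as in lemma \ref{lem:resonance} and $\psi$ as in lemma \ref{lem:agmon}. Since $K$ does
not connect distinct wells,
\[
 (H_\cW-E)\Pi_\cW\psi=-\Pi_\cW K\Pi_{\rm out}\psi,
\]
and the right-hand side has norm at most $n\rme^{-4n}$. For all wells but at most one, $E$ is at
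distance at least $\rme^{-2n}$ from the spectrum of $H_\cW$. For those wells
$\|\Pi_\cW\psi\|\leq n\rme^{-2n}$. Together with the complement of all wells, they carry mass at
most $2^nn^2\rme^{-4n}+4\rme^{-8n}\leq\rme^{-n}$. The remaining mass lies in a single well, which
we call the well of $\psi$.

As $Bx=0$ has at least $2^{n/2}$ solutions, the min-max principle shows that $H$ has at least
$2^{n/2}$ eigenvalues not exceeding $\Gamma n\leq n/800$. This proves (a).

For (b), let $800\leq\beta\leq1/(10\Gamma)$. By the last paragraph,
$\cZ\geq2^{n/2}\rme^{-n/10}$. The eigenvalues above $n/800$ thus have total Gibbs weight at most
$2^n\rme^{-n}/\cZ$, which tends to $0$. Every eigenvalue is at least $-\Gamma n$, so
$p_\alpha\leq2^{-n/2}\rme^{n/5}$. By Bessel's inequality, at most
$2|\cW|\leq2\rme^{\ent(2\delta)n}$ of the $\psi_\alpha$ have a given well $\cW$. Since
$\ent(2\delta)<0.02$ and $0.22<\frac12\log2$, their total weight tends to $0$, uniformly in $\cW$.
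Consequently, if $\alpha$ and $\alpha'$ are drawn independently from the Gibbs weights, then with
probability tending to $1$ both eigenvalues are at most $n/800$ and the two wells are different.

Put $m_i^\alpha=\langle\psi_\alpha,Z_i\psi_\alpha\rangle$. If $\psi_\alpha$ has well $\cW$, and
$z_i=(-1)^{(x_\cW)_i}$, then
\begin{equation}\label{eq:magnetisation}
 \sum_i|m_i^\alpha-z_i|=2\sum_x|\psi_\alpha(x)|^2|x+x_\cW|\leq5\delta n .
\end{equation}
For eigenvectors with different wells it follows that
\[
 \sum_i(m_i^\alpha-m_i^{\alpha'})^2\geq4\cdot\frac n{12}-40\delta n>0.29\,n .
\]
Since $\Var_\beta(Z_i)=\frac12\sum_{\alpha,\alpha'}p_\alpha p_{\alpha'}
(m_i^\alpha-m_i^{\alpha'})^2$, we obtain (b).
\end{proof}

The bound $q(\psi)\geq1-10\delta=0.99$ announced after theorem \ref{thm:edge} is immediate from
\eqref{eq:magnetisation}.

\section{Examples}\label{sec:examples}

\subsection{Random regular codes}

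We use the configuration model, in which the $nd$ half-edges at the qubits are matched uniformly
at random with the $nd$ half-edges at the checks. For fixed $d$ the resulting graph is simple with
probability bounded away from zero, and conditionally on this it is a uniformly random Tanner graph
\cite{Wor}. It therefore suffices to work in this model. The first part of the next lemma is
Gallager's first-moment argument \cite{Gal}.

\begin{lemma}\label{lem:random}
Fix $d\geq2000$. With probability tending to $1$, a uniformly random Tanner graph of degree $d$ has
the barrier property, and all but at most $n^{2/3}$ of its qubits satisfy
$R(o)\geq R_n:=\lfloor\frac14\log_{2d}n\rfloor$.
\end{lemma}

\begin{proof}
Fix $x$ with $|x|=\rho n$, where $1/1000\leq\rho\leq1/12$. The half-edges at checks that are matched
to the support of $x$ form a uniformly random set of size $\rho nd$. Such a set is obtained by
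selecting half-edges independently with probability $\rho$ and conditioning on their number. The
conditioning event has probability at least $1/(nd+1)$, since $\rho nd$ is the most likely number.

Before conditioning, the checks are violated independently, each with probability
$\frac12(1-(1-2\rho)^{2d})\in[0.499,0.5]$. Hence
\[
 \mathbb P\bigl(|Bx|\leq n/200\bigr)\leq(nd+1)\bigl(0.501\,\rme^{\ent(1/100)}\bigr)^{n/2}
 \leq(nd+1)\rme^{-0.31n}.
\]
There are at most $\rme^{\ent(1/12)n}\leq\rme^{0.29n}$ choices of $x$. This proves the barrier
property.

Exploring the ball of radius $R_n$ about a qubit exposes $\Ord((2d)^{R_n})=\Ord(n^{1/4})$ half-edges.
Each is matched to a vertex already found with conditional probability $\Ord(n^{-3/4})$. So the ball
fails to be a tree with probability $\Ord(n^{-1/2})$, and Markov's inequality gives the second claim.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:edge}]
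The hypotheses imply $d\geq2000$. Take $\eta_0$ and $\beta_0$ from theorem \ref{thm:main}, and put
$\epsilon=\frac1{2\beta_0}\log\cosh(\beta_0\Gamma/2)$. Choose $\eta$ small enough for theorem
\ref{thm:loc}, and with $2\eta\leq\min(\eta_0,\epsilon,1)$. Let the graph satisfy the conclusions of
lemma \ref{lem:random}. Statements (a) and (b) then follow from theorem \ref{thm:loc}.

For every $h\in[-\eta,\eta]^n$, the operator $V+\sum_ih_iZ_i$ is a perturbation of range $r$ and
strength $2\eta$. By theorem \ref{thm:main}, the left-hand side of \eqref{eq:average} is at most
$C/R_n+Cn^{-1/3}$. By lemma \ref{lem:energy}, $\omega(H)/n$ is at most $\frac14-\epsilon$ at
$\beta=\beta_0$ and at least $\frac14+\epsilon$ at $\beta=-\beta_0$. It depends continuously on
$\beta$, which completes the proof.
\end{proof}

The high-temperature bound on the order parameter now follows from remark \ref{rem:cumulants} and the
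identity
\[
 \sum_\alpha p_\alpha q(\psi_\alpha)=\frac1n\sum_i\bigl(\Var_\beta(Z_i)+\omega(Z_i)^2\bigr).
\]

\subsection{Codes of large girth}

Gallager \cite{Gal} also constructed Tanner graphs of given degrees whose girth is at least a constant
multiple of $\log n$. On such graphs every qubit has an injectivity radius of order $\log n$. Taking
$d\geq100$, $\Gamma=1$ and $V=0$ in theorem \ref{thm:main}, we obtain Hamiltonians with no random
couplings for which
\[
 \Var_\beta(O)=\Ord\Bigl(\frac1{\log n}\Bigr),\qquad|\beta|\leq\beta_0,
\]
for each individual local observable and every eigenbasis.

Two questions remain. The first is whether a single threshold separates the regimes of theorem
\ref{thm:edge}. The second concerns the rate. The logarithm arises because we follow the dynamics only
until it reaches the cycles of the graph, and we expect the true variance to be much smaller.

\appendix
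\section{Propagation estimate}

For completeness we prove the form of the Lieb--Robinson bound \cite{LR} used in section
\ref{sec:proof}.

\begin{lemma}\label{lem:LR}
Let $O\in\cO_r(o)$ and $f_j(t)=\max_{P\in\{X_j,Y_j,Z_j\}}\|[O(t),P]\|$. Then
$\sum_{j\in F}f_j(t)\leq C\rme^{Ct-R}$ for $t\geq0$.
\end{lemma}

\begin{proof}
By the Jacobi identity,
\[
 \frac{\rmd}{\rmd t}[O(t),P]=\rmi\bigl[H,[O(t),P]\bigr]-\rmi\bigl[O(t),[H,P]\bigr].
\]
The first term generates a unitary conjugation, which preserves the norm. In the second, a term
$J_\sigma\sigma$ of $H$ contributes only if $\sigma\ni j$. In that case $[\sigma,P]$ is zero, or
$\pm2\rmi$ times a string supported in $\supp\sigma$. Hence
\[
 f_j(t)\leq f_j(0)+2\sum_{\sigma\ni j}|J_\sigma|\sum_{l\in\supp\sigma}\int_0^tf_l(t')\,\rmd t' .
\]
Let $f(t)=\sum_j\rme^{\min(\dist(j,o),R)}f_j(t)$. The weights of two qubits in the support of one
term differ by a factor at most $\rme^{2r}$, so
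\[
 f(t)\leq2s\rme^r+2ds\,\rme^{2r}\int_0^tf(t')\,\rmd t' .
\]
Gronwall's inequality gives $f(t)\leq C\rme^{Ct}$, and the weight is at least $\rme^{R-4}$ on $F$.
\end{proof}

\end{document}
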